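\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{prp}{\sc Proposition}[section]
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{rem}{\sc Remark}[section]
\def\beweis{{\it Proof.~}}
\def\Ende{$\blacksquare$\medskip}
\def\C{\mathbb{C}}
\def\X{\mathfrak{X}}
\def\vol{\mathop{\rm vol}}
\def\tr{\mathop{\rm tr}\nolimits}
\def\be#1{\begin{equation}\label{#1}}
\def\ee{\end{equation}}

\begin{document}

\begin{center}{\huge Borel's growth problem for\\[1mm] entire general solutions}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small\begin{center}{\bf Abstract}\end{center}
\begin{quote}If the general solution to an algebraic differential equation of arbitrary order is entire, then it is bounded by an iterated exponential whose height depends only on the order. The same holds for the flow of every complete algebraic vector field on an affine variety, and for equations of {\sc Painlev\'e} type with an entire tau function. No integrability is assumed.
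\end{quote}}

{\small\vspace{5mm}\begin{center}\begin{tabular}{rlr}
\ref{INTRO}.& Introduction&\pageref{INTRO}\\
\ref{GROWTH}.& The Growth Theorem&\pageref{GROWTH}\\
\ref{EXIT}.& Exit Functions&\pageref{EXIT}\\
\ref{DOM}.& Domination&\pageref{DOM}\\
\ref{MAX}.& A Maximum Principle&\pageref{MAX}\\
\ref{PROOF}.& Proof of the Growth Theorem&\pageref{PROOF}\\
\ref{APPL}.& Complete Vector Fields and Equations of Painlev\'e Type&\pageref{APPL}\\
\ref{APPA}.& Appendix A: Functions of Logarithmic Growth&\pageref{APPA}\\
\ref{APPB}.& Appendix B: Smoothing and Bergman Kernels&\pageref{APPB}
\end{tabular}\end{center}}\bigskip

\section{\bf Introduction}\label{INTRO}

Upper bounds for the solutions to an algebraic differential equation
\be{ADE}P(z,w,w',\ldots,w^{(m)})=0\ee
have usually been obtained in one of two ways. One may classify the solutions and read off their growth. Or one may control them by an auxiliary function that varies slowly, as {\sc Shimomura}~\cite{Sh} and {\sc Steinmetz}~\cite{St1,St2} did in proving that the first, second, and fourth {\sc Painlev\'e} transcendents have finite order. Both ways require detailed knowledge of the equation. The aim of this paper is a bound that requires none.

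Write $\exp_0(r)=r$ and $\exp_{k+1}(r)=e^{\exp_k(r)}$. In 1899 {\sc Borel}~\cite{Bo} asserted that real solutions to (\ref{ADE}) on a half-line are eventually bounded by $\exp_{m+1}$. This is false, since already for $m=2$ there is no bound at all \cite{BBV}. For {\it entire} solutions the question was posed again by {\sc Eremenko} and by {\sc Rubel}~\cite{Ru}. {\sc Hayman}~\cite{Ha}, following {\sc Bank}~\cite{Ba} for $m=2$, conjectured that every solution meromorphic on the plane satisfies
\be{HAY}T(r,w)<a\exp_{m-1}(br^c)\ee
for some constants $a,b,c$; see \cite{NW} for the history. This is known for $m=1$ ({\sc Gol'dberg}~\cite{Go}) and for special classes, among them generic factorisable equations \cite{NW} and the {\sc Briot-Bouquet} equations $P(w,w^{(m)})=0$ \cite{ELN,ENZ,Ma}. On the geometric side, complete algebraic vector fields have been classified on $\C^2$ by {\sc Brunella}~\cite{Br2} and on $(\C^*)^n$ by {\sc Anders\'en}~\cite{An}. We know of no bound by iterated exponentials that holds in every dimension, even for complete polynomial vector fields on $\C^n$.

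Let $P$ be irreducible. A point of the hypersurface $P=0$ in $\C^{m+2}$ at which $\partial P/\partial w^{(m)}\ne0$ is called a {\it regular initial datum}. It determines a unique local solution, and these solutions form the {\it general solution} to (\ref{ADE}).

\begin{thm}\label{T1}Suppose that the general solution to {\rm(\ref{ADE})} is entire, or merely that the regular initial data with entire solution form a non-pluripolar subset of the hypersurface $P=0$. Then every solution with regular initial datum is entire and satisfies
$$\max_{|z|=r}|w(z)|\le\exp_N(Cr)\quad(r\ge1),\qquad N=(m+2)^2,$$
with some constant $C=C(w)$.\end{thm}

This gives a bound of the kind {\sc Borel} asked for in every order. It is not the full conjecture (\ref{HAY}). The height $N$ exceeds the conjectured value $m$, entire solutions confined to a pluripolar set of initial data are not covered, and solutions with poles are reached only through an entire tau function (Theorem~\ref{T4}).

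The proof runs as follows. The time a solution needs to reach the level $c$ defines a plurisubharmonic function $u_c$ of the initial datum (section~\ref{EXIT}). If the growth is too fast, we obtain a chain of such functions that belong to separated time scales and have logarithmic growth on an enormous ball. For reasons of dimension, one of them is dominated by the slower ones (section~\ref{DOM}). A maximum principle along the trajectories shows that this cannot happen (section~\ref{MAX}). Standard tools are collected in two appendices.

\section{\bf The Growth Theorem}\label{GROWTH}

\subsection{\it Phase spaces}A {\it phase space} is a smooth irreducible affine variety $Y\subset\C^\nu$ of dimension $n\ge1$ on which $x_1,\ldots,x_n$ are local coordinates at every point. An example is $Y=\C^n$. Let $X$ be a regular algebraic vector field on $Y$ with local flow $\Phi_t$, let $f$ be a regular function on $Y$, and set
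$$F(x,t)=f(\Phi_t(x))=\sum_{k=0}^\infty X^kf(x)\,\frac{t^k}{k!}.$$

\begin{thm}\label{T2}Suppose that $F(x,\cdot)$ is entire for all $x$ in some non-pluripolar subset of $Y$. Then $F$ is holomorphic on $Y\times\C$, and
$$|F(x,t)|\le\exp_{N}\big(C(1+|t|)(1+|x|)^C\big),\qquad N=(n+1)^2,$$
holds with some constant $C$.\end{thm}

\begin{rem}\rm Only $f\circ\Phi_t$ is assumed to be entire; the flow itself may have singularities. The height cannot be less than $n$, since the complete system $x_k'=x_1\cdots x_k$ $(1\le k\le n)$ has the solution $x_k=\exp_k(t)$. The example $x_1'=1$, $x_2'=g(x_1)$ with $g$ entire shows that algebraicity is needed.\end{rem}

\subsection{\it Notation}We write $dd^cu=i\partial\bar\partial u$ and $du\wedge d^cu=i\partial u\wedge\bar\partial u$, and regard real $(1,1)$-forms as {\sc Hermite} forms. Thus $dd^cu(X)=X\bar Xu$ and $(du\wedge d^cu)(X)=|Xu|^2$. Plurisubharmonic (psh) functions may be identically $-\infty$ on components of their domain. We assume $0\in Y$ and set
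$$H=\log(1+|x|^2),\quad\omega=dd^cH,\quad Y_h=\{x\in Y:H(x)<h\},\quad\vol E=\int_E\omega^n.$$
Since $Y$ is algebraic, $\vol Y$ is finite. For smooth psh functions $\psi$ and $0\le j\le n$ we set
$$\mu_j(\psi;h)=\int_{Y_h}(dd^c\psi)^j\wedge\omega^{n-j}.$$
Both $X$ and $f$ are given by polynomials. By {\sc Cauchy}'s existence theorem there is thus some $C_0\ge1$ such that
\be{CAUCHY}\omega(X)\le e^{C_0(1+H)},\qquad|F(x,t)|\le e^{C_0(1+H(x))}\quad{\rm for}~|t|\le e^{-C_0(1+H(x))}.\ee
Up to the end of section~\ref{PROOF}, the letters $C,C_1,C_2$ denote constants that depend only on $Y$ and $C_0$, and `large' means larger than such a constant, unless it refers to $d$. The value of $C$ may change from line to line.

\subsection{\it From many solutions to all}The first assertion of Theorem~\ref{T2} is of the classical {\sc Hartogs-Lelong} type. By (\ref{CAUCHY}) the psh functions $g_k=\frac1k\log|X^kf/k!|$ satisfy $g_k\le2C_0(1+H)$. Suppose that $\sup_Y(g_k-2C_0H)$ does not tend to $-\infty$. Then (\ref{COMPACT}) in Appendix~A and {\sc Fatou}'s lemma give $\limsup g_k>-\infty$ almost everywhere. Since negligible sets are pluripolar \cite{BT}, this holds outside a pluripolar set, against our hypothesis. Hence $g_k\to-\infty$ locally uniformly, and $F$ is holomorphic on $Y\times\C$. The identity theorem yields
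\be{SHIFT}F(\Phi_s(x),t)=F(x,s+t)\quad(t\in\C,~|s|~{\rm small}).\ee

\section{\bf Exit Functions}\label{EXIT}

\subsection{\it The conformal radius}Fix $L\ge1$ and let $c\ge e^{C_0(2+L)}$. For $H(x)\le L$ we denote by $D_c(x)$ the component of $\{t:|F(x,t)|<c\}$ that contains $t=0$. It is simply connected by the maximum principle. Let $r_c(x)\in(0,\infty]$ be its conformal radius at $0$. We call
$$u_c(x)=-\log r_c(x)$$
the {\it exit function} of level $c$. {\sc Koebe}'s one-quarter theorem gives
\be{KOEBE}|F(x,t)|<c\quad{\rm for}~|t|<\tfrac14e^{-u_c(x)}.\ee

\begin{prp}\label{PEXIT}The exit functions have the following properties.
\begin{itemize}
\item[{\bf a.}] $u_c\le C_0(1+H)$, and $u_c$ decreases uniformly to $-\infty$ as $c\to\infty$.
\item[{\bf b.}] $e^{u_c(x)}$ is continuous in $(x,c)$.
\item[{\bf c.}] $u_c$ is psh on $Y_L$.
\item[{\bf d.}] Where $u_c$ is finite, $Xu_c$ and $X\bar Xu_c$ exist and are continuous, and
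\be{LIOUVILLE}X\bar Xu_c=e^{2u_c},\qquad|Xu_c|\le2e^{u_c}.\ee
\end{itemize}\end{prp}

\beweis Assertion {\bf a.}\ follows from (\ref{CAUCHY}) and the fact that $F$ is bounded on compact sets.

Let $(x_k,c_k)\to(x,c)$. Every compact subset of $D_c(x)$ eventually lies in $D_{c_k}(x_k)$. This proves {\bf b.}\ if $F(x,\cdot)$ is constant. Otherwise $D_c(x)\ne\C$. Let $D\ni0$ be a domain each of whose compact subsets lies in infinitely many $D_{c_k}(x_k)$. Then $|F(x,\cdot)|\le c$, and so $|F(x,\cdot)|<c$, holds on $D$, whence $D\subset D_c(x)$. By {\sc Carath\'eodory}'s kernel theorem the normalised {\sc Riemann} maps converge locally uniformly, and {\bf b.}\ follows.

For {\bf c.}\ we use the theorem of {\sc Maitani} and {\sc Yamaguchi} \cite{MY}, see also \cite[Theorem~1.1]{Be}: {\it if $D\subset\C^n\times\C$ is pseudoconvex and $k_x$ is the {\sc Bergman} kernel of the slice $\{t:(x,t)\in D\}$, then $\log k_x(t,t)$ is psh on $D$.} We apply it to $\{|F|<c\}$ over a coordinate ball, where $k_x(0,0)=1/(\pi r_c(x)^2)$.

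Finally, let $g$ map the unit disc conformally onto $D_c(x)$, with $g(0)=0$ and $g'(0)=r=r_c(x)$. From (\ref{SHIFT}) we obtain
$$u_c(\Phi_{g(\zeta)}(x))=-\log\big(|g'(\zeta)|(1-|\zeta|^2)\big)\quad(|\zeta|~{\rm small}).$$
Hence $X\bar Xu_c(x)=r^{-2}$ and $Xu_c(x)=-g''(0)/(2r^2)$. Both depend continuously on $x$, and {\sc Bieberbach}'s inequality $|g''(0)|\le4r$ gives (\ref{LIOUVILLE}). \Ende

\subsection{\it Re-scaling}For $\delta>0$, the exit functions of the re-scaled field $\X=\delta X$ are $u_c+\log\delta$. They satisfy (\ref{LIOUVILLE}) with $\X$ in place of $X$.

\begin{rem}\rm The function $e^{u_c}$ is the density of a leafwise {\sc Poincar\'e} metric. The use of its psh variation in the theory of foliations goes back to {\sc Brunella}~\cite{Br1}.\end{rem}

\section{\bf Domination}\label{DOM}

\subsection{\it A local form of Siu's inequality}One may think of the largest $j$ for which $\mu_j(\psi;\cdot)$ is not negligible as the number of variables on which $\psi$ depends. If adding a second function $p$ does not raise this number, then $p$ is dominated by $\psi$ in the following sense.

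\begin{prp}\label{PDOM}Let $K$ be large, $\ell\ge K^{n+3}$, and $L=\ell^{2n+2}$. Let $\psi,p\ge0$ be smooth psh functions on $Y_{L+1}$ with $\psi+p\le K(1+H)$, and assume that for some $j$, $0\le j\le n$,
\be{GAP}\mu_j(\psi;K)\ge1/K\quad{\rm and}\quad\mu_i(\psi+p;L)\le1/L\quad(j<i\le n).\ee
Then there exists a psh function $\varphi$ on $Y_\ell$ such that
\be{DOMIN}\varphi+p\le2K^{n+2}\psi+2\quad{\rm and}\quad\sup_{H\le K}\varphi\ge-2K^2.\ee\end{prp}

This is an analogue of {\sc Siu}'s bigness criterion \cite{Siu} and of its arithmetic version due to {\sc Yuan}~\cite{Yu}. Like these it is proved by counting dimensions.\medskip

\beweis Set $\epsilon=1/\ell$, $b=\lceil K^{n+2}\rceil$, and
$$g=b\psi+\epsilon H,\qquad\hat g=g+b(p+1)+\epsilon(H-L/2).$$
Both weights are strictly psh. From $bK\le2\ell$ and $\epsilon L\ge\ell^3$ we obtain
\be{GHAT}\hat g\le g\le b\psi+1\quad{\rm on}~Y_\ell,\qquad\hat g\ge g+b(p+1)\quad{\rm on}~Y_L\setminus Y_{L/2}.\ee
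All these data remain fixed while $d\to\infty$. We use the spaces $\mathcal H_g$ and $\mathcal H_{\hat g}$ of holomorphic functions on $Y_L$, with $\|q\|_g^2=\int_{Y_L}|q|^2e^{-dg}\omega^n$; see Appendix~B.

By (\ref{GAP}) we have $\int_{Y_K}(dd^cg)^n\ge b^j\epsilon^{n-j}/K$. Lemma~\ref{LBERG}\,{\bf a.}\ thus yields a subspace $\mathcal V\subset\mathcal H_g$ with
\be{LOWER}\dim\mathcal V\ge\frac{d^nb^j\epsilon^{n-j}}{CK},\qquad\int_{Y_K}|q|^2e^{-dg}\omega^n\ge e^{-d}\|q\|_g^2\quad(q\in\mathcal V).\ee
Next we expand $(dd^c\hat g)^n=(b\,dd^c(\psi+p)+2\epsilon\omega)^n$. We estimate $\mu_i(\psi+p;L/2)$ by Lemma~\ref{LMASS} for $i\le j$ and by (\ref{GAP}) for $i>j$. Since $b^n/L\le\epsilon^n$, this gives
$$\int_{Y_{L/2}}(dd^c\hat g)^n\le CK^nb^j\epsilon^{n-j}+Cb^n/L\le CK^nb^j\epsilon^{n-j}.$$
Lemma~\ref{LBERG}\,{\bf b.}\ yields a closed subspace $\mathcal W\subset\mathcal H_{\hat g}$ of codimension at most $Cd^nK^nb^j\epsilon^{n-j}$ such that
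\be{UPPER}\|q\|^2_{\hat g}\le2\int_{Y_L\setminus Y_{L/2}}|q|^2e^{-d\hat g}\omega^n\quad(q\in\mathcal W).\ee
As $b\ge K^{n+2}$ and $K$ is large, $b\dim\mathcal V$ exceeds the codimension of $\mathcal W$.

We apply Lemma~\ref{LBERG}\,{\bf c.}\ on $Y_{L+1/2}$ to the weight $p+H/(2L)$. Together with {\sc Hartogs}' lemma it provides holomorphic functions $Z=Z_d$ such that
$$\tfrac1d\log|Z|^2\to p+H/(2L)~~{\rm in}~L^1(Y_L),\qquad\tfrac1d\log|Z|^2\le p+1~~{\rm on}~Y_L.$$
By the dimension count there exist $q_1,\ldots,q_b\in\mathcal V$ with $\max_a\|q_a\|_g=1$ and
$$q_0=-\sum_{a=1}^bq_aZ^a\in\mathcal W.$$
From (\ref{UPPER}) and (\ref{GHAT}) it follows that $\|q_0\|_{\hat g}^2\le2b^2$. The mean value inequality and (\ref{GHAT}) then give, for large $d$,
\be{COEFF}|q_a|^2\le e^{d(b\psi+2)}\quad{\rm on}~Y_\ell\qquad(0\le a\le b).\ee
The polynomial $\sum_{a=0}^bq_a(x)\xi^a$ vanishes at $\xi=Z(x)$. Hence it equals $(\xi-Z(x))S(x,\xi)$ with $S$ holomorphic. The function
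$$\varphi_d(x)=\frac1{2\pi d}\int_0^{2\pi}\log|S(x,e^{i\theta})|^2\,d\theta$$
is psh, and by {\sc Jensen}'s formula
\be{JENSEN}\varphi_d+\frac1d\log^+|Z|^2=\frac1{2\pi d}\int_0^{2\pi}\log\Big|\sum_{a=0}^bq_ae^{ia\theta}\Big|^2d\theta.\ee
By (\ref{COEFF}) the right hand side is at most $b\psi+2+o(1)$ on $Y_\ell$. By {\sc Mahler}'s inequality it is at least $\frac1d\log(4^{-b}|q_a|^2)$ for each $a$. Now (\ref{LOWER}) and $g\ge0$ show that $|q_a|^2\ge e^{-d}/\vol Y$ for some $a$ at some point of $Y_K$. At this point
$$\varphi_d\ge-1-o(1)-(p+1)\ge-2K^2.$$
We pass to a sub-sequence that converges on each component of $Y_\ell$, either in $L^1_{\rm loc}$ or locally uniformly to $-\infty$. The psh limit $\varphi$ satisfies the first inequality in (\ref{DOMIN}) almost everywhere, and hence everywhere, since $\varphi+p$ is psh and $\psi$ is continuous. The second inequality follows from {\sc Hartogs}' lemma. \Ende

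\section{\bf A Maximum Principle}\label{MAX}

\subsection{\it Bounded sub-solutions}Bounded psh functions on $Y$ are constant. We need a quantitative version for functions that are subharmonic only with respect to certain nearly degenerate metrics. For a positive form $\Omega$, the trace is given by $(\tr_\Omega\alpha)\,\Omega^n=n\,\alpha\wedge\Omega^{n-1}$.

\begin{prp}\label{PMAX}Let $B$ be large, and let $Q:Y_\ell\to[0,1]$ be continuous, and smooth on $G=\{Q>0\}$. Let $\Theta\ge0$ be a smooth closed $(1,1)$-form on $G$, and assume that
\begin{itemize}
\item[{\bf 1.}] $dd^cQ\le\Theta\le dd^c\Psi$ on $G$, where $\Psi$ is smooth and psh on $Y_\ell$ and $0\le\Psi\le B(1+H)$;
\item[{\bf 2.}] $\tr_{\Theta+\epsilon\omega}dd^cQ\ge1/B$ at $x\in G$ whenever $0<\epsilon\le B^{-1}e^{-C_0H(x)}$;
\item[{\bf 3.}] $\int_{Y_1}Q\,\omega^n\ge1/B$.
\end{itemize}
Then $\ell\le\exp_{n-1}(B^{4n+8})$.\end{prp}

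\beweis We set $m_j(h)=\int_{G\cap Y_h}Q\,\Theta^j\wedge\omega^{n-j}$ and claim that
\be{REC}m_j(h/2)\le B_1\Big(\frac1h+e^{nC_0h}\sum_{i=j+1}^nm_i(h)\Big)\qquad(2\le h\le\ell/2)\ee
holds with $B_1=CB^{n+1}$, and that the term $1/h$ may be omitted if $j=0$.

Let $\zeta=\zeta_0(H/h)$, where $\zeta_0$ is smooth, $0\le\zeta_0\le1$, $\zeta_0=1$ on $[0,\frac12]$, $\zeta_0=0$ on $[1,\infty)$, and $|\zeta_0'|\le3$. Then $d\zeta\wedge d^c\zeta\le\frac5h\,dd^c(H^2/h)$. For $\eta>0$ set $Q_\eta=\max(Q-\eta,0)$, so that $\zeta^2Q_\eta$ has compact support in $G$. With $T_i=\Theta^i\wedge\omega^{n-1-i}$ consider
$$I_i=\int\zeta^2Q_\eta\,dd^cQ\wedge T_i\qquad(0\le i<n).$$
These integrals will be estimated in two ways. First, $dd^cQ\le\Theta$ gives
\be{FIRST}I_i\le m_{i+1}(h).\ee
Secondly, $T_i$ is closed and positive. Integration by parts and the {\sc Cauchy-Schwarz} inequality give
$$I_i=-\int\zeta^2dQ_\eta\wedge d^cQ_\eta\wedge T_i-2\int\zeta Q_\eta\,d\zeta\wedge d^cQ_\eta\wedge T_i\le\int Q_\eta^2\,d\zeta\wedge d^c\zeta\wedge T_i.$$
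From $\Theta\le dd^c\Psi$ and Lemma~\ref{LMASS}, applied on $Y_{2h}$, it follows that
\be{SECOND}I_i\le\frac5h\,\mu_{i+1}(\Psi+H^2/h;h)\le\frac{CB^n}h.\ee
With $\epsilon=B^{-1}e^{-C_0h}$, hypothesis {\bf 2.}\ yields
$$n\,dd^cQ\wedge(\Theta+\epsilon\omega)^{n-1}\ge B^{-1}(\Theta+\epsilon\omega)^n\ge B^{-1}\epsilon^{n-j}\Theta^j\wedge\omega^{n-j}\quad{\rm on}~G\cap Y_h,$$
and therefore
$$\epsilon^{n-j}\int\zeta^2Q_\eta\,\Theta^j\wedge\omega^{n-j}\le nB\sum_{i=0}^{n-1}\binom{n-1}i\epsilon^{n-1-i}I_i.$$
For $i<j$ we use (\ref{SECOND}) and $\epsilon^{n-1-i}\le\epsilon^{n-j}$, and for $i\ge j$ we use (\ref{FIRST}). Letting $\eta\to0$ proves (\ref{REC}).

Now set $h_1=B^{2n+4}$ and $h_{j+1}=e^{(nC_0+3)h_j}$, and suppose $\ell\ge2h_n$. Then
$$m_j(h_j/2)\le2B_1/h_j\qquad(j=n,n-1,\ldots,1).$$
For $j=n$ this follows from (\ref{REC}), where the sum is empty. If it holds for all $i>j$, then $\sum_{i>j}m_i(h_j)\le2nB_1/h_{j+1}$, and it follows for $j$ from (\ref{REC}) and $2nB_1e^{-3h_j}\le1/h_j$. Finally, (\ref{REC}) with $j=0$ and $h=2$ gives
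$$1/B\le m_0(1)\le2nB_1^2e^{2nC_0}/h_1\le C/B^2,$$
which is false for large $B$. Thus $\ell<2h_n\le\exp_{n-1}(h_1^2)$. \Ende

\subsection{\it Fast exit functions are not dominated by slow ones}This is the step in which (\ref{LIOUVILLE}) is used.

\begin{prp}\label{PFAST}There is a constant $A_0=A_0(n)$ with the following property. Let $\Lambda$ be large, $\ell\ge2$, and $0<\delta\le e^\Lambda$. Let $U$ and $V$ be exit functions of $\X=\delta X$ on $Y_\ell$, let $\varphi$ be psh on $Y_\ell$, and assume that
\begin{itemize}
\item[{\bf 1.}] $U,V,\varphi\le\Lambda(1+H)$;
\item[{\bf 2.}] $\varphi+U^+\le0$ on $\{V<1\}$;
\item[{\bf 3.}] $U\ge A_0$, $V\le-1$, and $\varphi\ge-\Lambda$ on a set $E\subset Y_1$ with $\vol E\ge\frac12\vol Y_1$.
\end{itemize}
Then $\ell\le\exp_n(C\Lambda)$.\end{prp}

\beweis We work on $Y_{\ell-1}$. Let $u$, $v$, and $\sigma$ be the smoothings (Appendix~B), with a sufficiently small radius, of
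$$U^+,\qquad e^V,\qquad{\rm and}\qquad\max\big(\varphi/(4\Lambda),-2\big).$$
They are psh and not smaller than the original functions. Also $\log v$ is psh, since $v$ is an average of functions with psh logarithm.

By (\ref{LIOUVILLE}) we have $|\X e^V|\le2e^{2V}$ and $0\le\X\bar\X e^V\le5e^{3V}$. These derivatives exist and are continuous also where $V=-\infty$, because this set is invariant under the flow. Lemma~\ref{LFRIED} thus gives
\be{LEAF}\begin{array}{lll}
dd^cu(\X)\ge\frac12e^{2u},&|\X u|\le3e^u&{\rm on}~\{u\ge1\},\\[1mm]
dd^cv(\X)\le6,&|\X v|\le3&{\rm on}~\{v<1\}.\end{array}\ee
Hypothesis {\bf 2.}\ and the uniform continuity of $U^+$ and $e^V$ show that on $\{v<1\}$,
\be{SIGMA}\sigma\le0,\qquad{\rm and}\qquad\sigma>-1~~{\rm implies}~~u\le4\Lambda+1.\ee

We fix the constants
$$M=200n,\quad\eta=\frac1{2000Mn},\quad a=\log(3M),\quad A_0=a+1+1/\eta,$$
and define on $\{v<1\}$
$$\chi=-\log(1-v),\quad y=u+M\chi,\quad\xi=u-\chi-a,\quad Q=\max(1-e^{-\eta\xi}+\sigma,0).$$
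Since $\xi\to-\infty$ as $v\to1$, setting $Q=0$ elsewhere gives a continuous function with $0\le Q\le1$. By (\ref{SIGMA}),
\be{ONG}\xi>0\quad{\rm and}\quad0\le\chi<u-a,\quad u\le4\Lambda+1\qquad{\rm on}~G=\{Q>0\}.\ee
On $E$ we have $\chi\le1$, $\xi\ge1/\eta$, and $\sigma\ge-\frac14$, hence $Q\ge\frac14$. This gives hypothesis {\bf 3.}\ of Proposition~\ref{PMAX}. We will verify the other two with $B=e^{C\Lambda}$ and
$$\Theta=dd^c(e^y+\sigma)=\alpha+\beta+\gamma+dd^c\sigma,$$
where $\alpha=e^ydd^cu$, $\beta=Me^ydd^c\chi$, and $\gamma=e^ydy\wedge d^cy$ are non-negative forms on $G$.

We have $dd^c\chi=e^\chi dd^cv+d\chi\wedge d^c\chi$. Hence (\ref{LEAF}) gives $|\X\chi|\le3e^\chi$ and $dd^c\chi(\X)\le15e^{2\chi}$. Since $e^\chi\le e^u/(3M)$ on $G$,
$$\alpha(\X)\ge\tfrac12e^{y+2u},\qquad\beta(\X)\le e^{y+2u},\qquad\gamma(\X)\le16e^{y+2u}.$$
For $\epsilon\le B^{-1}e^{-C_0H}$ we also have $\epsilon\omega(\X)\le1$ by (\ref{CAUCHY}). Thus $(\beta+\gamma+\epsilon\omega)(\X)\le36\,\alpha(\X)$. All traces being taken with respect to $\Theta+\epsilon\omega$, we obtain
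\be{TRACES}\tr(\alpha+dd^c\sigma)\ge\frac{(\alpha+dd^c\sigma)(\X)}{(\Theta+\epsilon\omega)(\X)}\ge\frac1{37},\qquad\tr\beta\le n,\qquad\tr\gamma\le1.\ee
With $\kappa=\eta e^{-\eta\xi-y}\le1$ we have on $G$
$$dd^cQ=\kappa\big(\alpha-\beta/M-\eta e^yd\xi\wedge d^c\xi\big)+dd^c\sigma.$$
In particular $dd^cQ\le\Theta$. From $d\xi=dy-(M+1)d\chi$ and $d\chi\wedge d^c\chi\le dd^c\chi$ it follows that $e^yd\xi\wedge d^c\xi\le2\gamma+8M\beta$. Therefore (\ref{TRACES}) and (\ref{ONG}) yield
$$\tr dd^cQ\ge\kappa\Big(\frac1{37}-\frac nM-2\eta-8\eta Mn\Big)\ge\frac\kappa{100}\ge e^{-C\Lambda}.$$

It remains to construct $\Psi$. Let $\theta$ be smooth, convex and increasing on $[0,\infty)$, with $\theta(s)=s^2$ for $s\le4\Lambda+1$ and $\theta'\le10\Lambda$. Then $dd^c\theta(u)\ge dd^cu+du\wedge d^cu$ on $G$. Since $\log v$ is psh, $dv\wedge d^cv\le v\,dd^cv$. Hence $\log(1+v)$ is psh, and
$$dv\wedge d^cv\le dd^cv\le4\,dd^c\log(1+v)\quad{\rm on}~\{v<1\}.$$
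By (\ref{ONG}) the function $\Psi=e^{C\Lambda}(\theta(u)+\log(1+v)+\sigma+2)\ge0$ satisfies $\Theta\le dd^c\Psi$ on $G$. By hypothesis {\bf 1.}\ it is at most $B(1+H)$, after enlarging $B=e^{C\Lambda}$. Proposition~\ref{PMAX} now gives $\ell-1\le\exp_n(C\Lambda)$. \Ende

\begin{rem}\rm Passing from $\xi$ to the bounded function $1-e^{-\eta\xi}$ is the familiar device of {\sc Diederich-Forn{\ae}ss} and {\sc Donnelly-Fefferman}. It requires the gradient to be controlled by the {\sc Levi} form. Here that is known only in the direction of $X$, and the metric $\Theta$ is chosen so that one direction is enough.\end{rem}

\section{\bf Proof of the Growth Theorem}\label{PROOF}

\subsection{\it The key estimate}Let $C_1$ be the constant of Lemma~\ref{LHARN}, set $A=A_0+C_0C_1+3C_0+1$, and let $C_2\ge(n+1)A$ be large. Given $R\ge1$ we define
$$K_0=C_2+\log R,\qquad K_{k+1}=\exp_{n+1}(K_k),\qquad L=K_{n+1}+2,\qquad c_*=e^{C_0(2+L)},$$
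and $s(c)=\sup_{Y_L}(u_c-3C_0H)$ for $c\ge c_*$. We claim that
\be{KEY}s(c_*)\le-\log R.\ee
This implies Theorem~\ref{T2}. Indeed, for given $(x,t)$ take $R=5(1+|t|)e^{3C_0H(x)}$. Then $x\in Y_L$, and (\ref{KEY}) and (\ref{KOEBE}) give $|F(x,t)|<c_*$. From $K_{n+1}=\exp_{N-1}(e^{C_2}R)$ with $N=(n+1)^2$ it follows that $c_*\le\exp_N(CR)$.

\subsection{\it A chain of time scales}Suppose that (\ref{KEY}) fails. By Proposition~\ref{PEXIT}, $e^{s(c)}$ is continuous and decreases to zero. Hence there are levels $c_0>c_1>\cdots>c_{n+1}>c_*$ with
$$s(c_k)=-\log R-(n+1-k)A.$$
We have no upper bound for these levels, and need none. The normalised functions $U_k=u_{c_k}-s(c_k)$ satisfy
\be{CHAIN}U_k\le3C_0H,\qquad U_i\le U_k+(k-i)A\quad(i\le k)\ee
on $Y_L$. Lemma~\ref{LHARN} shows that
\be{BELOW}U_k\ge-C_0C_1\quad{\rm on}~Y_1,~{\rm outside~a~set~of~volume}\le\tfrac14\vol Y_1.\ee
By smoothing we obtain smooth psh functions $p_k$ on $Y_{L-1}$ with $U_k^+\le p_k\le U_k^++1$. The sums $\psi_k=p_0+\cdots+p_k$ satisfy $0\le\psi_k\le K_0(1+H)$.

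\subsection{\it The contradiction}Let $j_k$ be the largest $j\le n$ with $\mu_j(\psi_k;K_k)\ge1/K_k$; note that $j=0$ is admissible. Both $dd^c\psi_k$ and $K_k$ increase with $k$, so
$$0\le j_0\le j_1\le\cdots\le j_{n+1}\le n.$$
Thus $j_k=j_{k+1}$ for some $k\le n$. We fix this $k$ and write $K=K_k$ and $\ell=K_{k+1}^{1/(2n+2)}$. Proposition~\ref{PDOM} applies to $\psi=\psi_k$ and $p=p_{k+1}$. It yields a psh function $\varphi_0$ on $Y_\ell$ with
$$\varphi_0+p_{k+1}\le2K^{n+2}\psi_k+2,\qquad\sup_{H\le K}\varphi_0\ge-2K^2.$$
In particular, $\varphi_0\le K^{n+4}(1+H)$ and $\sup(\varphi_0-3K^{n+4}H)\ge-4K^{n+5}$. By Lemma~\ref{LHARN},
\be{BELOW2}\varphi_0\ge-5K^{n+5}\quad{\rm on}~Y_1,~{\rm outside~a~set~of~volume}\le\tfrac14\vol Y_1.\ee
We now re-scale with $\log\delta=-s(c_k)-3C_0-1\le K$. The exit functions of $\delta X$ of levels $c_{k+1}$ and $c_k$ are
$$U=U_{k+1}+A-3C_0-1\qquad{\rm and}\qquad V=U_k-3C_0-1.$$
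Set $\varphi=\varphi_0-K^{n+5}$ and $\Lambda=6K^{n+5}$. Then hypothesis {\bf 1.}\ of Proposition~\ref{PFAST} holds. On $\{V<1\}$ we have $\psi_k\le C$ by (\ref{CHAIN}), hence
$$\varphi+U^+\le\varphi+p_{k+1}+A\le CK^{n+2}-K^{n+5}\le0,$$
which is hypothesis {\bf 2.} Hypothesis {\bf 3.}\ follows from (\ref{CHAIN}), (\ref{BELOW}), (\ref{BELOW2}), and the choice of $A$. We conclude that
$$\exp_{n+1}(K)^{1/(2n+2)}=\ell\le\exp_n(CK^{n+5}),$$
with $C$ independent of $C_2$. This is false, since $K\ge C_2$ is large. Thus (\ref{KEY}), and with it Theorem~\ref{T2}, is proved. \Ende

\section{\bf Complete Vector Fields and Equations of Painlev\'e Type}\label{APPL}

\subsection{\it Proof of Theorem~\ref{T1}}The regular initial data form the phase space
$$Y=\{(z,w_0,\ldots,w_m,s):P=0,~s\,\partial P/\partial w_m=1\}$$
of dimension $m+1$, with local coordinates $z,w_0,\ldots,w_{m-1}$. In these coordinates $X=\partial_z+\sum_{i<m}w_{i+1}\partial_{w_i}$ is a regular vector field on $Y$. For $f=w_0$ we have $F(x,t)=w(z+t)$, where $w$ is the solution with initial datum $x$. Now apply Theorem~\ref{T2}. \Ende

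\subsection{\it Complete vector fields}A vector field is called {\it complete} if its flow exists for all complex times.

\begin{thm}\label{T3}The flow of every complete polynomial vector field on $\C^n$ satisfies
$$|\Phi_t(x)|\le\exp_N\big(C(1+|t|)(1+|x|)^C\big),\qquad N=(n+1)^2.$$
On any irreducible affine variety of dimension $n$, every trajectory of a complete algebraic vector field satisfies $|\Phi_t(x)|\le\exp_N(C_x(1+|t|))$.\end{thm}

\beweis The first assertion is Theorem~\ref{T2} applied to the coordinate functions. In the second case, the complement of a suitable hypersurface is isomorphic to a phase space $Y$, on which the estimate holds locally uniformly in $x$. Any other point is the centre of an analytic disc whose boundary lies in $Y$, and the maximum principle applies to $\Phi_t$ on this disc. \Ende

\begin{rem}\rm That a holomorphic family of automorphisms cannot iterate exponential growth at will is also the idea behind {\sc Demailly}'s counterexample \cite{De} to {\sc Serre}'s problem, which rests on {\sc Lelong}'s comparison of growth along fibres. This example suggested the use of psh functions of the initial datum.\end{rem}

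\subsection{\it Equations of Painlev\'e type}Each of {\sc Painlev\'e}'s equations (I), (II), and (IV) has a function $W$, rational in $z,w,w'$, whose poles are simple with residue $-1$. It satisfies $W'=w$, $W'=w^2$, and $W'=w^2+2zw$, respectively, and is called the first integral in \cite{St2}. The tau function $\tau=e^{-\int W\,dz}$ is entire. This feature alone limits the growth, whatever the order of the equation.

\begin{thm}\label{T4}Let $W$ be a rational function of $z,w,\ldots,w^{(m)}$. Suppose that for a non-pluripolar set of regular initial data of {\rm(\ref{ADE})}, $W$ continues along the solution to a meromorphic function on $\C$ whose poles are simple with negative integer residues. Then for each of these solutions
$$T(r,g)\le\exp_{N-1}(Cr)\quad(r\ge1),\qquad N=(m+3)^2,$$
holds with $C=C(g)$ for every meromorphic function $g$ that is algebraic over $\C(z,W,W',\ldots)$.\end{thm}

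\beweis We remove the zeros of the denominator of $W$ from the phase space and adjoin a coordinate $\tau$ with $\tau'=-W\tau$. The new phase space has dimension $m+2$, and $\tau$ is entire for a non-pluripolar set of initial data. Theorem~\ref{T2} and {\sc Cauchy}'s estimate give $T(r,\tau^{(k)})\le\exp_{N-1}(Cr)$ for each $k$. Since $W=-\tau'/\tau$, the function $g$ satisfies an algebraic equation over $\C(z,\tau,\ldots,\tau^{(k)})$ for some $k$. Hence $T(r,g)=O\big(\sum_{i\le k}T(r,\tau^{(i)})+\log r\big)$ as $r\to\infty$. \Ende

\begin{rem}\rm For (I), (II), and (IV) the sharp bounds $T(r,w)=O(r^{5/2})$, $O(r^3)$, and $O(r^4)$ of \cite{Sh,St1} are of course far better. Theorem~\ref{T4} applies in every order, and needs neither a {\sc Lax} pair nor any knowledge of the limit functions of the re-scaling process.\end{rem}

\section{\bf Appendix A: Functions of Logarithmic Growth}\label{APPA}

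The first lemma is a form of the {\sc Chern-Levine-Nirenberg} inequality.

\begin{lem}\label{LMASS}If $\psi$ is smooth and psh on $Y_h$ with $0\le\psi\le Kh$, then
$\mu_j(\psi;h/2)\le(3K)^j\vol Y$.\end{lem}

\beweis The continuous psh function $\tilde\psi=\max(\psi,3K(H-h/2))$ equals $\psi$ on $Y_{h/2}$, and equals $3K(H-h/2)$ for $H>5h/6$. By {\sc Stokes}' theorem the positive measure $(dd^c\tilde\psi)^j\wedge\omega^{n-j}$ (see \cite{BT}) has mass $(3K)^j\vol Y_h$ on $Y_h$. \Ende

On a connected compact {\sc K\"ahler} manifold $(\tilde Y,\tilde\omega)$, the $\tilde\omega$-psh functions with supremum $0$ are bounded in $L^1$, see \cite{GZ}. We take for $\tilde Y$ a resolution of the projective closure of $Y$, and choose $\tilde\omega\ge\omega$. If $g$ is psh on $Y$ and $s=\sup_Y(g-KH)$ is finite, then $(g-s)/K-H$ extends to such a function. Thus
\be{COMPACT}\int_Y(s+KH-g)\,\omega^n\le CK,\ee
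where the integrand is non-negative and $C$ depends only on $Y$.

\begin{lem}\label{LHARN}There is a constant $C_1\ge4$, depending only on $Y$, with the following property. Let $h\ge2C_1$, let $g\le K(1+H)$ be psh on $Y_h$, and suppose that $s=\sup_{Y_h}(g-3KH)\ge-Kh/2$. Then $g\ge s-C_1K$ holds on $Y_1$ outside a set of volume at most $\frac14\vol Y_1$.\end{lem}

\beweis The function $\tilde g=\max(g,3K(H-h/2))$ equals $3K(H-h/2)$ for $H\ge7h/8$. Hence it extends to a psh function on $Y$ with $\sup_Y(\tilde g-3KH)=s$. By (\ref{COMPACT}) and {\sc Chebyshev}'s inequality, $\tilde g\ge s-C_1K\ge-Kh$ holds outside a set of the stated volume, if $C_1$ is suitably chosen. On $Y_1$ we have $3K(H-h/2)<-Kh$, so $g=\tilde g$ at these points of $Y_1$. \Ende

\section{\bf Appendix B: Smoothing and Bergman Kernels}\label{APPB}

\subsection{\it Smoothing}On a relatively compact subset of $Y$, convolution $J_\rho$ in the coordinates $x_1,\ldots,x_n$ with a radial kernel of small radius $\rho$ is well defined. If $g$ is psh and locally bounded, then $J_\rho g$ is smooth and psh, and $J_\rho g\ge g$. The following is {\sc Friedrichs}' lemma.

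\begin{lem}\label{LFRIED}If $g$ is real and $g$, $Xg$, $X\bar Xg$ are continuous, then $XJ_\rho g\to Xg$ and $X\bar XJ_\rho g\to X\bar Xg$ locally uniformly as $\rho\to0$.\end{lem}

\beweis The commutators $[X,J_\rho]$, $[\bar X,J_\rho]$, and $[X,[\bar X,J_\rho]]$ have kernels of size $O(\rho^{-2n})$ supported within distance $\rho$ of the diagonal. Hence they are uniformly bounded on continuous functions. They tend to zero on smooth functions, and so on all continuous functions. It remains to note that
$$X\bar XJ_\rho-J_\rho X\bar X=[X,[\bar X,J_\rho]]+[\bar X,J_\rho]X+[X,J_\rho]\bar X.\quad\blacksquare$$

\subsection{\it Bergman kernels}Let $g$ be smooth and strictly psh near the closure of $Y_h$. Let $\mathcal H_g$ be the {\sc Hilbert} space of holomorphic functions on $Y_h$ with norm $\|q\|_g^2=\int_{Y_h}|q|^2e^{-dg}\omega^n$, and let $(e_k)$ be an orthonormal basis. We use the well-known asymptotics
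\be{BERG}d^{-n}\sum_k|e_k|^2e^{-dg}\,\omega^n\longrightarrow\gamma_n(dd^cg)^n\qquad(d\to\infty),\ee
locally uniformly on $Y_h$, where $\gamma_n=1/((2\pi)^nn!)$; see \cite{En,Ber}. The upper bound comes from the mean value inequality. The lower bound comes from correcting a {\sc Gauss} peak by {\sc H\"ormander}'s $L^2$-estimate, which is available because $Y_h$ is a {\sc Stein} domain spread over $\C^n$.

\begin{lem}\label{LBERG}Let $D\Subset Y_h$ be open and non-empty, and set $\mu=\gamma_n\int_D(dd^cg)^n$. For all sufficiently large $d$ there exist
\begin{itemize}
\item[{\bf a.}] a subspace of $\mathcal H_g$ of dimension at least $\mu d^n/2$ on which
$\int_D|q|^2e^{-dg}\omega^n\ge e^{-d}\|q\|_g^2$;
\item[{\bf b.}] a closed subspace of codimension at most $3\mu d^n$ on which
$\int_D|q|^2e^{-dg}\omega^n\le\frac12\|q\|_g^2$;
\item[{\bf c.}] holomorphic functions $Z_d$ on $Y_h$ such that $\frac1d\log|Z_d|^2\to g$ in $L^1_{\rm loc}$.
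\end{itemize}\end{lem}

\beweis The form $\int_D|q|^2e^{-dg}\omega^n$ on $\mathcal H_g$ has eigenvalues $1\ge\lambda_1\ge\lambda_2\ge\cdots$, and $\sum\lambda_k=(\mu+o(1))d^n$ by (\ref{BERG}). This proves {\bf b.}

Cover $\bar D$ by finitely many coordinate balls whose doubles lie in $Y_h$. Vanishing to order $i$ at their centres imposes $O(i^n)$ linear conditions, and makes the form at most $4^{-i}e^{O(d)}\|q\|_g^2$. By the min-max principle, $\lambda_k\le\exp(a_1d-a_2k^{1/n})$ with $a_1,a_2>0$ independent of $d$ and $k$. Thus the sum of the eigenvalues below $e^{-d}$ tends to zero, and {\bf a.}\ follows.

For {\bf c.}\ consider $Z=\sum\xi_ke_k$ with independent standard complex {\sc Gauss} variables $\xi_k$. Almost surely the series converges locally uniformly. The expectation of $\big|\log(|Z(x)|^2/\sum|e_k(x)|^2)\big|$ is an absolute constant. Hence for some choice $Z=Z_d$ the integral of this quantity over $Y_h$ is bounded independently of $d$, and (\ref{BERG}) completes the proof. \Ende

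\end{document}
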